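\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,enumitem,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem*{assumptionH}{Assumption H}
\newcommand{\R}{\mathbb R}
\newcommand{\Rd}{\mathbb R^d}
\newcommand{\Sd}{\mathbb S^d}
\renewcommand{\P}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\cc}{\mathbf c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\capa}{cap}

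\title{Discrete uniformization of Delaunay triangulations and Liouville quantum gravity in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define a discrete conformal embedding of an abstract, unweighted graph into the $d$-sphere in terms of the Green function of its $d$-Laplacian. We apply it to the Delaunay triangulation of points sampled from Gaussian multiplicative chaos. In every dimension and throughout the subcritical phase, the embedding recovers the positions of all vertices, up to a M\"obius transformation and an error tending to zero. In particular, the embedded graphs converge to $d$-dimensional Liouville quantum gravity. We also prove that for $d\geq3$ simple random walk on these graphs does not converge to Brownian motion modulo time change, so the linear methods of the planar theory do not apply.
\end{abstract}
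\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A planar map carries a conformal structure in its combinatorics. One extracts it by circle packing or by the Tutte embedding, and this gives meaning to the statement that a random planar map converges to Liouville quantum gravity (LQG). In this paper we construct an embedding which plays this role in dimension $d\geq3$, and we prove that it converges for a natural random triangulation of the $d$-sphere. There are three reasons to want such a result.
\begin{itemize}
\item Bou-Rabee and Gwynne \cite{BG} proved that a weighted random walk on the Delaunay triangulation of Gaussian multiplicative chaos converges to Brownian motion modulo time change. They took this as evidence that Delaunay triangulations are discrete versions of conformally flat metrics, an idea raised for sphere packings in \cite{BC}. Their weights, however, are computed from the positions of the vertices. We show that for these graphs the adjacency relation alone determines the conformal structure.
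\item LQG has been constructed in higher dimensions \cite{Cer,DHKS,DGZ}. To our knowledge, Theorem~\ref{thm:A} is the first result for $d\ge3$ in which a random graph converges to it under an embedding intrinsic to the graph.
\item The planar results \cite{GMS20,GMS21} rest on an invariance principle for simple random walk \cite{GMS22}. For our graphs that principle is false when $d\geq3$ (Theorem~\ref{thm:C}). Theorem~\ref{thm:B} is the nonlinear statement which replaces it.
\end{itemize}

\subsection{Main results}

Fix $d\geq2$ and $\gamma\in(0,\sqrt{2d})$. A \emph{$\gamma$-chaos} on an open subset of $\Rd$ is the Gaussian multiplicative chaos measure $e^{\gamma\Phi}dx$ of a Gaussian field $\Phi$ whose mean is smooth and whose covariance is $-\log|x-y|$ plus a smooth function. A \emph{chart} is a M\"obius map from the unit sphere $\Sd\subset\R^{d+1}$ onto $\Rd\cup\{\infty\}$, possibly reversing orientation. The class of $\gamma$-chaoses is preserved by changes of chart.

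A random finite non-atomic measure $\mu$ on $\Sd$ is a \emph{$\gamma$-LQG measure} if every point outside a deterministic finite set has a neighborhood on which the law of $\mu$, read in a chart, is absolutely continuous with respect to that of a $\gamma$-chaos. Given $\mu$, let $\Lambda_m$ be a Poisson process of intensity $m\mu$. Its \emph{Delaunay graph} $\G_m$ joins two points if they lie on the boundary of an open spherical cap containing no point of $\Lambda_m$. Once there are at least $d+2$ points, this is almost surely the edge graph of the simplicial polytope which they span.

We now forget the positions. Let $\G=(\V,\E)$ be any finite connected graph, and write $\nabla f(e)$ for the increment of $f:\V\to\R$ along an arbitrarily oriented edge. We say that $f$ is \emph{$d$-harmonic} at $v$ if
\[
\sum_{w\sim v}|f(w)-f(v)|^{d-2}(f(w)-f(v))=0 .
\]
The \emph{Green function} $u_{a,b}$ with poles $a,b\in\V$ is the minimizer, unique up to an additive constant, of $\frac1d\sum_e|\nabla u(e)|^d-u(a)+u(b)$. Equivalently,
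\begin{equation}\label{eq:green}
\sum_{e\in\E}|\nabla u_{a,b}(e)|^{d-2}\nabla u_{a,b}(e)\nabla\varphi(e)=\varphi(a)-\varphi(b)\qquad\text{for all }\varphi:\V\to\R .
\end{equation}

In $\Rd$, the Green function with poles $\infty$ and $b$ is a multiple of $\log|x-b|$. This suggests exponentiating Green functions to measure distances, and then locating each vertex from its distances to a few marked ones. Mark vertices $v_\infty,v_0,\dots,v_d$, put $u_i:=u_{v_\infty,v_i}$, and let
\begin{equation}\label{eq:kappahat}
\hat\kappa:=\frac1{\log2}\max_{x\in\V}\min\{u_0(v_1)-u_0(x),\ u_1(v_0)-u_1(x)\}.
\end{equation}
For $1\le i,j\le d$ define
\begin{equation}\label{eq:distances}
\begin{aligned}
\ell_0(x)&:=e^{(u_0(x)-u_0(v_1))/\hat\kappa},&\ell_i(x)&:=\ell_0(v_i)\,e^{(u_i(x)-u_i(v_0))/\hat\kappa},\\
y_i(x)&:=\tfrac12\big(\ell_0(x)^2+\ell_0(v_i)^2-\ell_i(x)^2\big),\quad&\Gamma_{ij}&:=\tfrac12\big(y_i(v_j)+y_j(v_i)\big).
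\end{aligned}
\end{equation}
The \emph{$d$-harmonic embedding} of the marked graph is
\begin{equation}\label{eq:embedding}
F(x):=\ell_0(x)\,\frac{\Gamma^{-1/2}y(x)}{|\Gamma^{-1/2}y(x)|}\in\Rd .
\end{equation}
If $y(x)=0$, the fraction stands for a fixed unit vector. If the marks are not distinct, $\hat\kappa\le0$, or $\Gamma$ is not positive definite, we set $F\equiv0$. Note that $F$ does not involve $\gamma$.

When the marks are affinely independent points of $\Sd$, their \emph{normalized chart} is the unique chart $\psi$ such that $\psi(v_\infty)=\infty$, $\psi(v_0)=0$, $|\psi(v_1)|=1$, and the matrix with columns $\psi(v_1),\dots,\psi(v_d)$ is symmetric and positive definite.

\begin{theoremA}[Convergence of the embedding]\label{thm:A}
Let $d\geq2$, $\gamma\in(0,\sqrt{2d})$, and let $\mu$ be a $\gamma$-LQG measure. Mark $d+2$ independent uniform vertices of $\G_m$. Let $F_m$ be the $d$-harmonic embedding and $\psi_m$ the normalized chart. Then, with $\dist$ the chordal metric on $\Rd\cup\{\infty\}$,
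\[
\max_{v\in\Lambda_m}\dist\big(F_m(v),\psi_m(v)\big)\to0\qquad\text{in probability as }m\to\infty .
\]
In particular, the image under $F_m$ of the uniform measure on vertices converges in law to $\psi_*\mu/\mu(\Sd)$, where $\psi$ is the normalized chart of $d+2$ independent samples from $\mu$.
\end{theoremA}

Behind Theorem~\ref{thm:A} is the uniform convergence of discrete nonlinear potential theory. A continuous function $h\in W^{1,d}_{\rm loc}$ is $d$-harmonic if $\operatorname{div}(|\nabla h|^{d-2}\nabla h)=0$. This notion and the measure $|\nabla h|^ddx$ are conformally invariant, so both make sense on $\Sd$.

\begin{theoremA}[Convergence of Green functions and of the Dirichlet problem]\label{thm:B}
There is a constant $\kappa=\kappa(d,\gamma)\in(0,\infty)$ such that, for every $\gamma$-LQG measure, the following limits hold in probability as $m\to\infty$.
\begin{enumerate}[label=(\alph*)]
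\item For each $\delta>0$, uniformly over vertices $a,b,x,y$ at mutual distances at least $\delta$,
\[
u_{a,b}(x)-u_{a,b}(y)-\kappa\log\frac{|x-b|\,|y-a|}{|x-a|\,|y-b|}\to0 .
\]
\item Let $U\subsetneq\Sd$ be a Lipschitz domain whose closure avoids the exceptional set of $\mu$, and let $h\in C(\Sd)$ be $d$-harmonic in $U$. Let $h_m$ be $d$-harmonic at the vertices in $U$ and equal to $h$ at the others. Then $\max_{\Lambda_m}|h_m-h|\to0$.
\end{enumerate}
\end{theoremA}

The corresponding statement for the ordinary graph Laplacian fails.

\begin{theoremA}[Simple random walk]\label{thm:C}
Let $d\geq3$ and let $\mu$ be a $\gamma$-chaos on a neighborhood of a closed ball $\overline U\subset\Rd$. Consider simple random walk on the Delaunay graph of $\Lambda_m$, linearly interpolated and stopped on leaving $U$. It is not true that its conditional law given the graph converges in probability, uniformly in the starting point, to that of stopped Brownian motion modulo time parameterization.
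\end{theoremA}

\subsection{Examples}

The basic example is the chaos of the rotation invariant log-correlated field on $\Sd$. Another is the Liouville measure on an even-dimensional sphere \cite{Cer}. Its field is obtained from that Gaussian field by adding a constant and finitely many logarithmic singularities, and then reweighting. The singularities form the exceptional set. Since M\"obius maps preserve caps, the law of the abstract graph $\G_m$ depends only on $\mu$ modulo M\"obius maps. Theorem~\ref{thm:A} says that in the limit nothing else about the normalized measure is lost.

\begin{remark}
The map $F_m$ need not be injective, but this can be repaired using only the graph. Among all realizations of $\G_m$ as a Delaunay graph, choose one whose uniform chordal distance from $F_m$ is within $1/|\Lambda_m|$ of the infimum. Since $\psi_m$ is a competitor, Theorem~\ref{thm:A} also holds for this realization.
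\end{remark}

\subsection{Prior work and proof idea}

In the plane, convergence of discrete conformal embeddings goes back to \cite{RS}. It was proved for circle packings of Poisson--Delaunay triangulations in \cite{IM}, for graphs built from LQG in \cite{GMS20,GMS21}, and for combinatorial random maps in, for example, \cite{HS,Hol,HY}. Our results are mainly of interest when $d\geq3$.

The idea of studying graphs in $\Rd$ through the energy $\sum|\nabla f|^d$ comes from Benjamini and Schramm \cite{BS}; see also \cite{BC}. It is related to the combinatorial modulus of \cite{Can,BK}. These works compare discrete and continuum quantities up to constants, whereas we need exact asymptotics. For homogeneous Poisson processes, quadratic energies were homogenized in \cite{Rou,BrC,AV}. In \cite{HSJ}, positions are recovered from unweighted graphs of growing degree when the sampling density is smooth.

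There are two difficulties in our setting. First, the graph has no single microscopic length scale, so the ergodic theorem is not directly available. Second, $\mu$ is singular, so convergence in $L^p(dx)$ would say nothing about a typical vertex.

We deal with the second difficulty through an \emph{overlap function} $N$, which counts the enlarged Voronoi cells covering a point. Enough moments of $N$ give a discrete form of Gehring's oscillation lemma \cite{Geh}, and hence equicontinuity; Sobolev inequalities on spheres are used in a similar way for degenerate equations in \cite{BeS}. Although $\mu$ has moments only below order $2d/\gamma^2$, we show that $N$ has all moments, uniformly in $m$. The reason is that a vertex counted by $N$ has an empty ball beside it at every smaller scale, and this forces the field to stay below a barrier. Truncation by barriers is a familiar tool for multiplicative chaos \cite{Ber}.

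For the first difficulty we use the subadditive cell problem of \cite{DM}, with a stopping argument in place of the ergodic theorem. Suppose that at some intensity a cube has unusually low energy with positive probability. At a much higher intensity, subdivide until each piece sees roughly the first intensity. The pieces have very different sizes, which is harmless because the $d$-energy is scale invariant. The saving therefore reappears at all high intensities, and this forces a deterministic limit.

\subsection{Discrete models of random geometry}

Like the mated-CRT map \cite{GMS21} and the Poisson--Voronoi tessellation of the Brownian disk \cite{GMS20}, the graph $\G_m$ is obtained by discretizing a continuum object. We do not give a combinatorial description of its law, and we do not treat its graph distance. So the search in \cite[Section 1.4]{BG} and \cite[Section 1.2]{DGZ} for an analog of \emph{uniform} planar maps remains open. The formula \eqref{eq:embedding} applies to any candidate model, and Assumption H below is a deterministic criterion for its convergence on Delaunay graphs.

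Theorem~\ref{thm:C} supplements the explicit counterexample in \cite[Theorem 6.1]{BG} with a natural random one. Heuristically, unit conductances act like a conductivity which grows with the local density of vertices. A continuum diffusion with log-correlated conductivity has a non-Brownian scaling limit at weak disorder \cite{ABK}.

\subsection{Open questions}

\begin{problem}
Is the error in Theorem~\ref{thm:A} polynomially small in $m$? Does the theorem hold at $\gamma=\sqrt{2d}$?
\end{problem}

\begin{problem}
Extend Theorem~\ref{thm:B}(b) to Riemannian manifolds which are not conformally flat, and read off the Weyl tensor from the graph.
\end{problem}

\begin{problem}
Find triangulations of $\Sd$ with explicit local weights whose $d$-harmonic embeddings converge to LQG.
\end{problem}

\subsection{Paper outline}

Section~\ref{sec:prelim} introduces the overlap function, the cell problem, and Assumption H. Under that assumption, Section~\ref{sec:pointwise} proves uniform convergence of $d$-harmonic functions and Section~\ref{sec:embedding} proves convergence of the embedding. Section~\ref{sec:verify} verifies the assumption for LQG. Section~\ref{sec:srw} proves Theorem~\ref{thm:C}.

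\subsection*{Conventions and notation}
\begin{itemize}
\item $|A|$ is Lebesgue measure, $|e|$ is the length of an edge, and $B_r(x)$ is an open ball, with $B_r=B_r(0)$.
\item Dyadic cubes are open. Those of level $n\geq0$ have side $2^{-n}$, and $\square:=(0,1)^d$.
\item An edge lies in a set if both its endpoints do, and $\D(f,A):=\sum_{e\text{ in }A}|\nabla f(e)|^d$. The \emph{energy measure} of $f$ puts mass $\frac12|\nabla f(e)|^d$ at each endpoint of each edge $e$.
\item Uniform convergence of functions on graphs is measured at the vertices.
\item $C$ is a finite constant which may change from line to line.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Nonlinear potential theory}

A function which is $d$-harmonic on a proper subset of a finite connected graph minimizes the energy given its values elsewhere. It obeys the maximum and comparison principles. The same holds in the continuum, where in addition an isolated singularity of a bounded $d$-harmonic function is removable \cite{HKM}. We glue functions by taking the pointwise median of three of them, which satisfies
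\begin{equation}\label{eq:median}
|\nabla\med(f_1,f_2,f_3)(e)|\le\max_i|\nabla f_i(e)| .
\end{equation}

\subsection{Geometry}

Let $S\subset\Rd$ be locally finite, with closed Voronoi cells $P_v$. An open set is \emph{empty} if it contains no point of $S$. Two points are adjacent in the Delaunay graph if their cells intersect, that is, if both lie on the boundary of an empty ball. Choose such a ball $O_e$ for each edge $e$. Define
\[
r_v:=\sup_{z\in P_v}|z-v|,\qquad \widehat B_v:=\overline{B_{2r_v}(v)},\qquad N(x):=\#\{v\in S:|x-v|\le\min(2r_v,1)\}.
\]
The number $r_v$ is the supremum of the radii of empty balls with $v$ on their boundary. Hence $N(x)$ is determined by $S\cap\overline{B_2(x)}$. The cell and the neighbors of $v$ are determined by $S\cap\widehat B_v$.

\begin{lemma}\label{lem:edges}
If every edge in a set $A$ has an endpoint with $r_v\le\frac12$, then
\[
\sum_{e\in A}|e|^d\le C\int_{\bigcup_{e\in A}O_e}N^2 .
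\]
\end{lemma}
\begin{proof}
We have $|e|^d\le C|O_e|$. If $x\in O_e$, then both endpoints of $e$ are counted by $N(x)$.
\end{proof}

Let $H$ be compact, let $\mathcal W$ be the set of vertices whose cells meet $H$, and assume that $\eps:=\max_{\mathcal W}r_v\le\frac12$. Given $f:S\to\R$, put $f^*(v):=\max_{w\sim v}|f(w)-f(v)|$ and
\[
g:=\sum_{v\in\mathcal W}\frac{f^*(v)}{r_v}1_{\widehat B_v},\qquad G:=\sum_{v\in\mathcal W}\frac{f^*(v)^d}{r_v^d}1_{\widehat B_v}.
\]

\begin{lemma}[Upper gradient]\label{lem:gradient}
We have $g^d\le N^{d-1}G$, and $\int G$ is at most $C$ times the energy of the edges incident to $\mathcal W$. If the cells of $v$ and $w$ both meet a segment or circular arc $\Gamma\subset H$ of diameter greater than $4\eps$, then
\[
|f(v)-f(w)|\le\int_\Gamma g .
\]
\end{lemma}
\begin{proof}
The first bound is H\"older's inequality and the second is immediate. The cells meeting $\Gamma$ form a connected subgraph, so $|f(v)-f(w)|$ is at most the sum of $f^*(z)$ over these cells $P_z$. For each of them, $\Gamma$ has length at least $r_z$ inside $\widehat B_z$.
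\end{proof}

\subsection{The cell problem}

For a bounded open set $U$, let $\V(U):=\{v:\widehat B_v\subset U\}$ and let $\E(U)$ be the set of edges with an endpoint in $\V(U)$. These edges lie in $U$. For $p\in\Rd$ let
\[
J(U,p):=\min\Big\{\sum_{e\in\E(U)}|\nabla f(e)|^d:\ f(v)=p\cdot v\text{ for }v\notin\V(U)\Big\}.
\]
This depends only on $S\cap U$. The ratio $J(U,p)/|U|$ is unchanged when $S$ and $U$ are dilated together; this is the reason for the exponent $d$. If $U_i\subset U$ are disjoint and open, then pasting minimizers gives
\begin{equation}\label{eq:subadd}
J(U,p)\le\sum_iJ(U_i,p)+|p|^d\sum_{e\in\E(U)\setminus\bigcup_i\E(U_i)}|e|^d .
\end{equation}

Now let $S_n\subset\Sd$ be finite sets. A subscript $n$ refers to the image of $S_n$ in a chart.

\begin{assumptionH}
There are constants $\cc,K\in[0,\infty)$ and a finite set $\Sigma\subset\Sd$ with the following properties.
\begin{enumerate}[label=(\Roman*)]
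\item The radius of the largest empty cap tends to zero.
\end{enumerate}
Moreover, each point of $\Sd\setminus\Sigma$ has a neighborhood $\Omega\subset\Rd$, in some chart, such that for every dyadic cube $Q$ with $\overline Q\subset\Omega$:
\begin{enumerate}[label=(\Roman*),start=2]
\item $\limsup_n\fint_QN_n^{d^2}\le K$;
\item $J_n(Q,p)\to\cc|p|^d|Q|$ for every $p\in\mathbb Q^d$.
\end{enumerate}
\end{assumptionH}

By (I), on any bounded part of a chart the spherical and Euclidean Delaunay graphs eventually agree, and the radii $r_v$ tend to zero uniformly. By (II) and Lemma~\ref{lem:edges}, every compact $H\subset\Omega$, with $\delta$-neighborhood $H^\delta$, satisfies
\begin{equation}\label{eq:volume}
\limsup_n\int_HN_n^{d^2}\le K|H|,\qquad\lim_{\delta\to0}\limsup_n\sum_{e\text{ in }H^\delta}|e|^d\le C|H| .
\end{equation}

Necessarily $\cc>0$. Indeed, apply Lemma~\ref{lem:gradient} to the minimizer for $J_n(Q,e_1)$ along the segments crossing $Q$ in direction $e_1$. The edges outside $\E_n(Q)$ which enter $G_n$ lie near $\partial Q$, so they contribute $o(1)$ by \eqref{eq:volume}. Thus
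\[
|Q|-o(1)\le\int_Qg_n\le C\big(J_n(Q,e_1)+o(1)\big)^{1/d}\Big(\int_QN_n\Big)^{1-1/d},
\]
which is impossible if $\cc=0$.

\section{From the cell problem to uniform convergence}\label{sec:pointwise}

Assumption H is in force throughout this section. The three lemmas are stated in one of its neighborhoods $\Omega$.

\subsection{Oscillation on spheres}

Let $\osc(f;\partial B)$ be the oscillation of $f$ over the vertices whose cells meet $\partial B$. These vertices separate the cells contained in $B$ from all others. So if $f$ is $d$-harmonic in $B$, its values in $B$ lie between its extreme values on these vertices.

\begin{lemma}\label{lem:osc}
Suppose that $\overline{B_{2R}(x)}\subset\Omega$, $0<r<R/2$, and $\D(f_n,B_{2R}(x))\le E$. Then
\[
\limsup_n\inf_{r\le\rho\le R}\osc(f_n;\partial B_\rho(x))^d\le\frac{CE}{\log(R/r)} .
\]
\end{lemma}
\begin{proof}
Let $s:=d^3/(d^2+d-1)$, so that $d-1<s<d$ and $(d-1)s/(d-s)=d^2$. Take two points $z_1,z_2$ of $\partial B_\rho(x)$ and a uniform random point $z$ of that sphere. Apply Lemma~\ref{lem:gradient} to the half great circle which starts at $z_i$ and passes through $z$, for $i=1,2$. The mean of the integral of $g_n$ along this arc is $C\rho\fint_{\partial B_\rho(x)}g_n\sin^{2-d}\theta$, where $\theta$ is the angle from $z_i$. Since $s>d-1$, the function $\sin^{2-d}\theta$ belongs to $L^{s/(s-1)}$ of the sphere. Hence, for large $n$ and all $\rho\in[r,R]$,
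\[
\osc(f_n;\partial B_\rho(x))\le C\rho\Big(\fint_{\partial B_\rho(x)}g_n^s\Big)^{1/s}.
\]
Let $o_n$ be the infimum of these oscillations, and let $A=B_{2\rho}(x)\setminus B_\rho(x)$ with $r\le\rho\le R/2$. Integrating over radii and using $g_n^d\le N_n^{d-1}G_n$ and H\"older's inequality gives
\[
o_n^d\le C\rho^d\Big(\fint_Ag_n^s\Big)^{d/s}\le C\Big(\fint_AN_n^{d^2}\Big)^{(d-1)/d^2}\int_AG_n .
\]
Now sum over $\lfloor\log_2(R/r)\rfloor$ disjoint annuli and use \eqref{eq:volume}.
\end{proof}

\subsection{Convergence of the energy}

The lower bound follows the blow-up method of \cite{FM}.

\begin{lemma}\label{lem:lower}
Suppose that, in an open subset of $\Omega$, the functions $f_n$ converge locally uniformly to a continuous $f$ and their energy measures converge vaguely to a locally finite measure $\nu$. Then $f\in W^{1,d}_{\rm loc}$ and $\nu\geq\cc|\nabla f|^ddx$.
\end{lemma}
\begin{proof}
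With $s>1$ as above, $g_n$ is locally bounded in $L^s$. Lemma~\ref{lem:gradient}, applied to segments, gives $\|f(\cdot+z)-f\|_{L^s}\le C|z|$ locally. So $f\in W^{1,s}_{\rm loc}$, and $f$ is approximately differentiable almost everywhere \cite[Section 6.1]{EG}. Fix a point $x$ of approximate differentiability at which $\nu(\overline Q)/|Q|$ converges to the Lebesgue density of $\nu$ as the dyadic cube $Q\ni x$ shrinks. Almost every point has these properties.

Fix $\sigma>0$ and a rational $p$ with $|p-\nabla f(x)|\le\sigma/(2\sqrt d)$. For $Q\ni x$ of side $r$, define
\[
\lambda(z):=f(x)+p\cdot(z-x),\qquad\chi(z):=(\dist(z,Q^c)-\sigma r)_+,\qquad H:=\{z\in\overline Q:|f-\lambda|\geq\chi\}.
\]
When $r$ is small, approximate differentiability gives $|H|\le C\sigma|Q|$. For large $n$, the function $\med(\lambda-\chi,f_n,\lambda+\chi)$ equals $\lambda$ off $\V_n(Q)$. It equals $f_n$ in $Q$ outside any fixed neighborhood of $H$. Therefore \eqref{eq:median}, \eqref{eq:volume} and (III) give
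\[
\cc|p|^d|Q|\le\nu(\overline Q)+C(1+|p|)^d\sigma|Q| .
\]
Divide by $|Q|$, let $r\to0$, and then let $\sigma\to0$.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $\varphi$ be continuous and in $W^{1,d}$ near a closed ball $\overline B\subset\Omega$. There are functions $\varphi_n\to\varphi$, uniformly on $B$, with $\limsup_n\D(\varphi_n,B)\le\cc\int_B|\nabla\varphi|^d$.
\end{lemma}
\begin{proof}
By mollification and a diagonal argument we may assume that $\varphi$ is smooth. Fix a large $j$. For each cube $Q$ of level $j$ meeting $B$, choose a rational $p_Q$ with $|p_Q-\nabla\varphi|\le C2^{-j}$ on $Q$. Write the minimizer for $J_n(Q,p_Q)$ as $p_Q\cdot v+w_Q(v)$. The maximum principle gives $|w_Q|\le C2^{-j}$. Put $\varphi_n:=\varphi+\sum_Qw_Q$.

On $\E_n(Q)$, the increments of $\varphi_n$ differ from those of the minimizer by at most $C2^{-j}|e|$. The remaining edges in $B$ lie within $o(1)$ of the faces of the cubes, and $\varphi_n=\varphi$ at their endpoints. By \eqref{eq:volume}, (III), and Minkowski's inequality,
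\[
\limsup_n\D(\varphi_n,B)^{1/d}\le\Big(\cc\sum_Q|p_Q|^d|Q|\Big)^{1/d}+C2^{-j}.
\]
Let $j\to\infty$ slowly with $n$.
\end{proof}

\begin{prop}\label{prop:limit}
Let $f_n$ be $d$-harmonic in an open set $U\subset\Sd\setminus\Sigma$, with locally bounded energy, and suppose that $f_n$ converges locally uniformly to a continuous $f$. Then $f$ is $d$-harmonic, and the energy measures converge vaguely in $U$ to $\cc|\nabla f|^ddx$.
\end{prop}
\begin{proof}
The statement is local, so we work in $\Omega$. Let $\nu$ be a subsequential limit of the energy measures. Take a ball with $\overline B\subset U$ and $\nu(\partial B)=0$, and a function $\eta\in C_c^\infty(B)$. Let $\varphi_n$ be given by Lemma~\ref{lem:upper} for $\varphi=f+\eta$. Choose $L$ so that, for all small $\sigma$, the function $\chi:=L(\dist(\cdot,B^c)-\sigma)_+$ exceeds $|\eta|$ wherever $\chi>0$.

In $B$, the function $\med(f_n-\chi,\varphi_n,f_n+\chi)$ equals $f_n$ near $\partial B$. For large $n$ it equals $\varphi_n$ at distance at least $2\sigma$ from $\partial B$. Let $A$ be the closed $3\sigma$-neighborhood of $\partial B$. Since $f_n$ minimizes energy, \eqref{eq:median} and \eqref{eq:volume} give
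\[
\nu(B)\le\cc\int_B|\nabla(f+\eta)|^d+C\nu(A)+CL^d|A| .
\]
Letting $\sigma\to0$ and using Lemma~\ref{lem:lower}, we get $\cc\int_B|\nabla f|^d\le\nu(B)\le\cc\int_B|\nabla(f+\eta)|^d$. Thus $f$ is $d$-harmonic, and the case $\eta=0$ identifies $\nu$.
\end{proof}

\subsection{The Dirichlet problem}

\begin{theorem}\label{thm:dirichlet}
Let $U\subsetneq\Sd$ be a Lipschitz domain with $\overline U\cap\Sigma=\emptyset$, and let $h\in C(\Sd)$ be $d$-harmonic in $U$. Let $h_n$ be $d$-harmonic at the vertices in $U$ and equal to $h$ at the others. Then $h_n\to h$ uniformly.
\end{theorem}
\begin{proof}
By the discrete and continuum comparison principles, it suffices to treat smooth exterior data $\varphi$. We show that the solutions, again denoted $h_n$, converge to a continuous function which is $d$-harmonic in $U$ and equals $\varphi$ elsewhere. Comparison with $\varphi$ and \eqref{eq:volume} bound the energy of $h_n$ near $\overline U$. By Lemma~\ref{lem:osc} and the maximum principle,
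\begin{equation}\label{eq:equi}
\lim_{r\to0}\limsup_n\osc_{B_r(x)}h_n=0
\end{equation}
for every $x\in U$.

For $x\in\partial U$, work in the chart at $x$, take $R$ small, and let $w_n:=(h_n-\sup_{B_{2R}(x)}\varphi)_+$. There is an arc from $x$ into the complement of $\overline U$. So for large $n$, each sphere $\partial B_\rho(x)$ with $r\le\rho\le R$ meets a cell where $w_n=0$. The maximum principle then gives $\max_{B_r(x)}w_n\le\osc(w_n;\partial B_\rho(x))$. Apply Lemma~\ref{lem:osc}, argue in the same way for $-h_n$, and let $r\to0$ and then $R\to0$. This proves \eqref{eq:equi} on $\partial U$.

By the Arzel\`a--Ascoli argument, every subsequence has a further subsequence with a continuous uniform limit. The limit is $d$-harmonic in $U$ by Proposition~\ref{prop:limit}, and it is unique by the comparison principle.
\end{proof}

\section{Convergence of the embedding}\label{sec:embedding}

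\subsection{The Green function}

Let $\omega$ be the area of the unit sphere in $\Rd$ and set $\kappa:=(\cc\,\omega)^{-1/(d-1)}$.

\begin{theorem}\label{thm:green}
Suppose that Assumption H holds, and let $a_n,b_n,y_n$ be vertices converging to distinct points $a,b,y$. Write $u_n=u_{a_n,b_n}$. Then
\[
e^{(u_n(x)-u_n(y_n))/\kappa}\to\frac{|x-b|\,|y-a|}{|x-a|\,|y-b|}
\]
uniformly over all vertices $x$, as functions with values in the compact space $[0,\infty]$.
\end{theorem}
\begin{proof}
\emph{Step 1. Compactness.} Let $T_tu:=\med(t-1,u,t+1)$. Testing \eqref{eq:green} with $T_tu_n$ gives
\begin{equation}\label{eq:trunc}
\sum_e|\nabla T_tu_n(e)|^d\le2\qquad\text{for all }t\in\R .
\end{equation}
Let $x\notin\Sigma\cup\{a,b\}$, and let $t_n$ be the value of $u_n$ at a vertex nearest to $x$. By Lemma~\ref{lem:osc} and the maximum principle, $T_{t_n}u_n$ satisfies \eqref{eq:equi}. Where its oscillation is less than one the truncation is inactive, so $u_n$ satisfies \eqref{eq:equi} as well.

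The set $\Sd\setminus(\Sigma\cup\{a,b\})$ is connected. After subtracting constants and passing to a subsequence, $u_n$ therefore converges there locally uniformly to a continuous function $u$. The energies are locally bounded by \eqref{eq:trunc}. Proposition~\ref{prop:limit} shows that $u$ is $d$-harmonic and that
\begin{equation}\label{eq:level}
\cc\int_{\{|u-t|<1\}}|\nabla u|^d\le2\qquad\text{for all }t\in\R .
\end{equation}
Near a point of $\Sigma\setminus\{a,b\}$, the maximum principle shows that $u$ is bounded, so the singularity is removable. Applying the maximum principle on small balls, we see that the convergence is uniform near that point too.

\emph{Step 2. The limit is a logarithm.} Use a chart with $b=0$ and $a=\infty$. This step is a case of a Liouville theorem of \cite{KV}, and we include a proof. The proof of Lemma~\ref{lem:osc} applies in the continuum with $g=|\nabla T_tu|$ and $N=1$. Together with \eqref{eq:level}, it gives $\theta>0$ such that $u$ oscillates by less than one on $B_{\theta|x|}(x)$ for every $x\neq0$. So the oscillation of $u$ on $A_R:=\{R<|x|<2R\}$ is bounded uniformly in $R$. By \eqref{eq:level}, so is $\int_{A_R}|\nabla u|^d$.

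Choose $\alpha\in\R$ so that $w:=\alpha\log|x|$ has the same flux as $u$ through spheres about the origin. Then $\Xi:=|\nabla u|^{d-2}\nabla u-|\nabla w|^{d-2}\nabla w$ is orthogonal to the gradient of every $W^{1,d}_{\rm loc}$ function which is constant near $0$ and constant near $\infty$. Let $\chi_R$ be a smooth radial cutoff rising from $0$ to $1$ within $A_R$, with $|\nabla\chi_R|\le C/R$. Let $m_R$ be the mean of $u-w$ on $A_R$. For $2r<R$, test $\Xi$ with $(u-w-m_r)\chi_r-(u-w-m_R)\chi_R$. We have $\Xi\cdot\nabla(u-w)\geq C^{-1}|\nabla(u-w)|^d$, and $\Xi$ is uniformly bounded in $L^{d/(d-1)}(A_R)$. The Poincar\'e inequality therefore yields
\[
\int_{2r<|x|<R}|\nabla(u-w)|^d\le C\|\nabla(u-w)\|_{L^d(A_r)}+C\|\nabla(u-w)\|_{L^d(A_R)} .
\]
The right side is bounded, so $\nabla(u-w)\in L^d(\Rd)$. It follows that the right side tends to zero as $r\to0$ and $R\to\infty$. Hence $u-w$ is constant.

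\emph{Step 3. The constant.} Fix $R$ with $\overline{A_R}\cap\Sigma=\emptyset$. Testing \eqref{eq:green} with $\chi_R$ and using H\"older's inequality and \eqref{eq:volume}, we see that $\D(u_n,A_R)$ stays bounded away from zero. So $\alpha\neq0$. Choose a smooth $\zeta:\R\to\R$ such that $\zeta(u)$ is $0$ near the inner boundary of $A_R$ and $1$ near the outer boundary. Test \eqref{eq:green} with the function equal to $\zeta(u_n)$ on $A_R$, to $0$ inside, and to $1$ outside. The increments of $u_n$ near $A_R$ tend to zero uniformly, so convergence of the energy measures gives
\[
1=\cc\int_{A_R}\zeta'(u)|\nabla u|^d=\cc\,\omega\,|\alpha|^{d-2}\alpha .
\]
Thus $\alpha=\kappa$. By M\"obius invariance of the cross-ratio, this proves the claim away from $a$ and $b$.

Finally, $u_n$ is subharmonic at $b_n$ and superharmonic at $a_n$. So on a small ball about $b$ it is bounded above by its values on the boundary, and on a small ball about $a$ it is bounded below by them. This gives uniform convergence in $[0,\infty]$.
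\end{proof}

\subsection{Proof of the main theorems}

The following is proved in Section~\ref{sec:verify}.

\begin{prop}\label{prop:verify}
Let $\mu$ be a $\gamma$-LQG measure. Every sequence $m\to\infty$ has a subsequence along which $\Lambda_m$ almost surely satisfies Assumption H. The constants $\cc,K$ depend only on $d$ and $\gamma$, and $\Sigma$ is the exceptional set of $\mu$. Moreover, almost surely $\mu$ gives no mass to any $(d-1)$-sphere.
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
It suffices to argue along such a subsequence. Theorem~\ref{thm:B}(b) is Theorem~\ref{thm:dirichlet}. Theorem~\ref{thm:B}(a) follows from Theorem~\ref{thm:green} and compactness.

Next, consider any sequence of marks converging to an affinely independent tuple, and use the normalized chart of the limit. By Theorem~\ref{thm:green}, the maximum in \eqref{eq:kappahat} converges to
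\[
-\kappa\log\min_x\max\{|x|,|x-v_1|\}=\kappa\log2 ,
\]
so $\hat\kappa\to\kappa$. The same theorem gives $\ell_i(x)\to|x-v_i|$ for $0\le i\le d$, uniformly in $[0,\infty]$. Let $V$ be the positive definite matrix with columns $v_1,\dots,v_d$. Then $\Gamma\to V^2$, and $y(x)\to Vx$ uniformly on bounded sets. So $F_m(x)\to x$ uniformly on $\{\delta\le|x|\le1/\delta\}$ for each $\delta>0$. Since $|F_m|=\ell_0$, the convergence is uniform in the chordal metric over all vertices.

By compactness, the error in Theorem~\ref{thm:A} tends to zero uniformly over marks in any compact set of affinely independent tuples. Given $\mu$, the law of the marks converges in total variation to that of independent samples from $\mu/\mu(\Sd)$. These are affinely independent because $\mu$ charges no sphere. This proves the first assertion of Theorem~\ref{thm:A}. The second follows because the empirical measure of $\Lambda_m$ converges in probability to $\mu/\mu(\Sd)$.
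\end{proof}

\section{Verifying the hypotheses}\label{sec:verify}

We first treat a reference chaos with an exact scaling property, and then transfer the result by absolute continuity.

\subsection{The reference chaos}

Let $\mathsf K\geq0$ be smooth, radial, and supported in $B_{1/2}$, with $\int\mathsf K^2=1$. Let $W$ be white noise on $\Rd\times(0,\infty)$. For integers $n\geq0$, let $\F_n$ be generated by $W$ up to time $n\log2$, and set
\[
X_n(x):=\int_0^{n\log2}\!\!\int_{\Rd}e^{ds/2}\,\mathsf K(e^s(x-y))\,W(\mathrm dy,\mathrm ds),\qquad Y_n:=\gamma X_n-\Big(d+\frac{\gamma^2}2\Big)n\log2 .
\]
The increments $X_n-X_{n-1}$ are independent smooth fields, distributed as $X_1(2^{n-1}\cdot)$. We use the following standard facts \cite{RV,Ber}. The measures $2^{dn}e^{Y_n}dx$ converge, in $L^1$ on each bounded set, to a $\gamma$-chaos $M$. It is invariant in law under isometries and has no atoms. For every ball $B$, the mass $M(B)$ has all negative moments. Finally, every $\gamma$-chaos is, up to a deterministic smooth positive factor, the limit in probability of $\eps^{\gamma^2/2}e^{\gamma\Phi_\eps}dx$, where $\Phi_\eps$ is a mollification of its field.

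For a smooth function $h$, write $\P_h$ and $\EE_h$ when $\Lambda$ is a Poisson process of intensity $e^hM$. Thus intensity $mM$ corresponds to the constant $t=\log m$. The construction has the following \emph{scaling property}:
\begin{equation}\label{eq:scaling}
\text{given }\F_n,\text{ the law of }2^n(\Lambda-x)\text{ is }\P_{h'},\text{ where }h'=(h+Y_n)(x+2^{-n}\,\cdot).
\end{equation}
Moreover, given $\F_n$, the restrictions of $\Lambda$ to sets at distance at least $2^{-n}$ are independent. By the negative moments, for each $k>0$ and each cube $Q$,
\begin{equation}\label{eq:empty}
\P_h[Q\text{ is empty}]\le C(k,|Q|)\,e^{-k\inf_Qh}.
\end{equation}

\begin{lemma}\label{lem:equiv}
\begin{enumerate}[label=(\alph*)]
\item For smooth $h$, the laws of $e^hM$ and $M$ are equivalent on bounded sets. If $\tau\in\R$ and $\|h-\tau\|_{C^d(B_{3d})}\le H$, then every event $A$ determined by $\Lambda\cap\square$ satisfies $\P_h[A]^2\le C_H\P_\tau[A]$ and $\P_\tau[A]^2\le C_H\P_h[A]$.
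\item On a small enough ball about any given point, the law of a $\gamma$-chaos is equivalent to that of $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
The field $X=\lim X_n$ has spectral density $\int_0^\infty e^{-ds}\hat{\mathsf K}(e^{-s}\xi)^2\,\mathrm ds\asymp(1+|\xi|)^{-d}$. So its Cameron--Martin space is $H^{d/2}(\Rd)$. Part (a) follows by multiplying $h-\tau$ by a cutoff and using the Cameron--Martin formula and the Cauchy--Schwarz inequality.

For (b), near the given point the two covariances differ by a kernel in $C_c^\infty(\R^{2d})$. This kernel defines a Hilbert--Schmidt form on $H^{-d/2}(\Rd)$. No nonzero element of that space is supported at a point. By compactness, the norm of the form on distributions supported in a ball therefore tends to zero as the ball shrinks. The Feldman--H\'ajek theorem \cite{Bog} gives equivalence of the centered fields on a small ball. Part (a) absorbs the mean and the smooth factor.
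\end{proof}

The shape of the field at scale $2^{-n}$ is controlled by
\[
R_n(x):=\|Y_n(x+2^{-n}\cdot)-Y_n(x)\|_{C^d(B_{3d})}+\|(Y_n-Y_{n-1})(x+2^{-n}\cdot)\|_{L^\infty(B_{3d})},\qquad R_0:=0 .
\]
The next lemma says that a point sees a given intensity at only boundedly many scales, and that the field is regular at those scales.

\begin{lemma}\label{lem:scale}
For all $A,\alpha,k>0$, the quantities
\[
\sup_n\EE e^{AR_n(0)},\qquad\EE\Big(\sum_ne^{-\alpha|Y_n(0)-s|}\Big)^k,\qquad\sum_n\EE e^{AR_n(0)-\alpha|Y_n(0)-s|}
\]
are finite, uniformly in $s\in\R$.
\end{lemma}
\begin{proof}
We have $R_n(0)\le C+\|Z_n\|$ for a centered Gaussian element $Z_n$ of a Banach space. Its norm is at most $C\sum_{l\le n}2^{l-n}\xi_l$, where the $\xi_l$ are copies of $\|X_1\|_{C^{d+1}(B_{3d})}$. Fernique's theorem and Jensen's inequality give the first bound.

The process $Y_n(0)$ is a random walk with negative drift. Its expected number of visits to a unit interval is therefore bounded uniformly in the interval. This gives the second bound for $k=1$. The Markov property then gives it for every integer $k$.

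For the third bound, write $Z_n=Z_n'+b_nX_n(0)/(n\log2)$, where $b_n=\EE[Z_nX_n(0)]$ and $Z_n'$ is independent of $X_n(0)$. The same geometric sum gives $\|b_n\|\le C$. By Jensen's inequality, $\|Z_n'\|$ has uniformly bounded exponential moments. It remains to bound $\sum_{n\geq1}\EE e^{\pm CX_n(0)/n-\alpha|Y_n(0)-s|}$. The exponential tilt costs a bounded factor and shifts $Y_n(0)$ by a bounded amount, so the second bound applies.
\end{proof}

By \eqref{eq:scaling} and \eqref{eq:empty}, the $\P_t$-probability that a given bounded set contains an empty cube of level $n$ is at most $C2^{dn}e^{-t}\EE e^{R_n(0)-Y_n(0)}\le Ce^{Cn-t}$. So there is $\beta=\beta(d,\gamma)>0$ such that, for every bounded $U$,
\begin{equation}\label{eq:mesh}
\P_t\big[\,r_v\le e^{-\beta t}\text{ for every cell }P_v\text{ meeting }U\,\big]\to1\qquad\text{as }t\to\infty .
\end{equation}
The same holds under $\P_{t+h}$ for each smooth $h$.

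\subsection{Moments of the overlap}

\begin{lemma}[Chaos below a barrier]\label{lem:barrier}
For each $q\geq2$ there are $\eta>0$ and $C<\infty$ such that, for every $b\geq1$, the set
\[
A^b:=\{x\in\overline{B_1}:\ e^{Y_l(x)}\le b2^{\eta l}\text{ for all }l\geq0\}
\]
satisfies $\|M(A^b)\|_q\le Cb$.
\end{lemma}
\begin{proof}
Let $A_n$ be defined by the constraints with $l\le n$. For cubes $Q$ of level $n$, put
\[
s_Q:=\int_{Q\cap A_n}2^{dn}e^{Y_n}\le b2^{\eta n},\qquad S_n:=\sum_Qs_Q,\qquad V_n:=\sum_Qs_Q^2 .
\]
Then $S_{n+1}\le S_n+\Delta_n$, where $\Delta_n:=\int_{A_n}2^{dn}e^{Y_n}(2^de^{Y_{n+1}-Y_n}-1)$. Given $\F_n$, the contribution of $Q$ to $\Delta_n$ is centered and has $L^q$ norm at most $Cs_Q$. The cubes split into $3^d$ classes, within each of which the contributions are conditionally independent. The Marcinkiewicz--Zygmund inequality gives $\|\Delta_n\|_q\le C\|V_n\|_{q/2}^{1/2}$.

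Fix $a$ with $1<a<\min(2,2d/\gamma^2)$, and let $\theta:=(a-1)(d-a\gamma^2/2)>0$. By Jensen's inequality, $\EE s_Q^a\le\EE e^{aY_n(0)}=2^{-(d+\theta)n}$. Hence
\[
\|V_n\|_1\le Cb2^{(\eta-\theta)n},\qquad\|V_n\|_q\le b2^{\eta n}\|S_n\|_q .
\]
Interpolate between these bounds with weight $1/(q-1)$ on the first, and choose $\eta:=\theta/(2q-2)$. This gives $\|V_n\|_{q/2}\le Cb2^{-\eta n}(1+\|S_n\|_q)$. Thus $T_n:=1+\max_{l\le n}\|S_l\|_q$ satisfies $T_n\le C+C(bT_n)^{1/2}$, and so $T_n\le Cb$. Finally $\EE[M(A^b)\mid\F_n]\le S_n$, and we conclude by martingale convergence and Fatou's lemma.
\end{proof}

\begin{prop}\label{prop:overlap}
For each integer $q\geq2$ there is $C_q<\infty$ such that, for every smooth $h$ and bounded set $U$,
\[
\EE_hN(x)^q\le C_q\exp\big(C_q\osc_{B_2(x)}h\big),\qquad\limsup_{t\to\infty}\sup_{x\in U}\EE_{t+h}N(x)^q\le C_q .
\]
\end{prop}
\begin{proof}
\emph{Step 1. One scale.} Let $\mathcal A$ be the set of points of $\overline{B_1}$ which lie on the boundary of an empty ball of diameter $\frac12$. Let $Z:=\#(\Lambda\cap\mathcal A)$, and let $h_+,h_-$ be the supremum and infimum of $h$ on $B_2$. We claim that for every $q$,
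\begin{equation}\label{eq:onescale}
\EE_hZ^q\le C\exp\big(C(h_+-h_-)-\tfrac12|h(0)|\big).
\end{equation}

Take $\eta$ from Lemma~\ref{lem:barrier} with exponent $2q$, and let $b\in[1,\infty]$ be minimal such that $\mathcal A\subset A^b$. An empty ball can be shrunk toward any point of its boundary. So there is $l_0=l_0(d)$ such that, for $x\in\mathcal A$ and every $l\geq0$, the ball $B_{2^{-l}}(x)$ contains an empty cube $Q\subset B_2$ of level $l+l_0$. Given $\F_l$, such a cube is empty with probability at most $Ce^{-k(h_-+\inf_QY_l)}$, by \eqref{eq:scaling} and \eqref{eq:empty}. Summing over $l$ and $Q$ gives, for $k>d/\eta$,
\[
\EE_hb^k\le1+Ce^{-kh_-}\sum_{l\geq0}2^{(d-\eta k)l}\,\EE e^{2kR_l(0)}\le C(1+e^{-h_-})^k .
\]
Taking also $k\geq4q$, we obtain
\[
\|M(\mathcal A)\|_q\le\sum_{i\geq0}\|M(A^{2^{i+1}})\|_{2q}\,\P_h[b\geq2^i]^{1/2q}\le C(1+e^{-h_-}).
\]
Adding points to $\Lambda$ can only shrink $\mathcal A$. By the Mecke formula \cite[Theorem 4.4]{LP}, the $j$th factorial moment of $Z$ is therefore at most $\EE_h(e^{h_+}M(\mathcal A))^j$. Hence $\|Z\|_q\le C(1+e^{h_+}+e^{h_+-h_-})$ for every $q$.

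The event $Z>0$ requires a point in $\overline{B_1}$ and an empty cube of level $l_0$ in $B_2$. So its probability is at most $C\min(e^{h_+},e^{-(2q+1)h_-})$. Now \eqref{eq:onescale} follows from $\EE_hZ^q\le\|Z\|_{2q}^q\,\P_h[Z>0]^{1/2}$.

\emph{Step 2. Summing over scales.} By translation take $x=0$. Let $N_j$ be the number of vertices counted by $N(0)$ with $2^{-j-1}<|v|\le2^{-j}$, and put $H_j:=|h(0)+Y_j(0)|$. After dilation by $2^j$ these vertices lie in $\mathcal A$. So \eqref{eq:scaling} and \eqref{eq:onescale} give
\begin{equation}\label{eq:Nj}
\EE_h[N_j^{2q}\mid\F_j]\le C\exp\big(C\osc_{B_{2^{1-j}}}h+CR_j(0)-\tfrac12H_j\big).
\end{equation}
Let $w_j:=e^{-H_j/8q}$. By H\"older's inequality in $j$, the Cauchy--Schwarz inequality, and Lemma~\ref{lem:scale},
\begin{align*}
\EE_h\Big(\sum_{j\geq j_0}N_j\Big)^q&\le\Big(\EE\Big(\sum_jw_j\Big)^{2q-1}\Big)^{1/2}\Big(\sum_{j\geq j_0}\EE_h\big[w_j^{1-2q}N_j^{2q}\big]\Big)^{1/2}\\
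&\le C\exp\big(C\osc_{B_{2^{1-j_0}}}h\big).
\end{align*}
The case $j_0=0$ is the first assertion. For the second, choose $j_0$ so that the oscillation is at most one around every point of $U$. When $h$ is replaced by $t+h$ and $t\to\infty$, the terms with $j<j_0$ tend to zero in $L^{2q}$, by \eqref{eq:Nj}.
\end{proof}

\subsection{Convergence of the cell problem}

Let $Z\geq0$ be a function of the points in a fixed bounded set. For a dyadic cube $Q=x_Q+2^{-n}\square$, let $Z(Q)$ be its value on $2^n(\Lambda-x_Q)$.

\begin{lemma}\label{lem:lln}
Suppose that $\limsup_t\EE_{t+h}Z\le a$ and $\limsup_t\EE_{t+h}Z^2\le A$ for every smooth $h$. Then for every $h$ and $\delta>0$,
\[
\lim_{j\to\infty}\limsup_{t\to\infty}\P_{t+h}\Big[2^{-dj}\sum_{Q\subset\square\text{ of level }j}Z(Q)>a+\delta\Big]=0 .
\]
\end{lemma}
\begin{proof}
Condition on $\F_j$. By \eqref{eq:scaling}, the hypotheses apply to each $Z(Q)$, and each is independent of all but boundedly many of the others. By Chebyshev's inequality, the limit superior of the conditional probability is at most $CA\delta^{-2}2^{-dj}$. Apply the reverse Fatou lemma.
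\end{proof}

Take $Z=\int_\square N^{d^2}$. The hypotheses hold by Proposition~\ref{prop:overlap}. For fixed $j$, the average in the lemma equals $Z$ with probability tending to one, by \eqref{eq:mesh}. Using \eqref{eq:scaling} once more, we find $K=K(d,\gamma)$ such that
\begin{equation}\label{eq:II}
\P_t\Big[\fint_QN^{d^2}>K\Big]\to0\qquad\text{for every dyadic cube }Q .
\end{equation}

\begin{prop}\label{prop:cell}
There is $\cc=\cc(d,\gamma)<\infty$ such that $J(Q,p)\to\cc|p|^d|Q|$ in $\P_t$-probability as $t\to\infty$, for every dyadic cube $Q$ and $p\in\Rd$.
\end{prop}
\begin{proof}
By homogeneity assume that $|p|=1$. Let $Z:=J(\square,p)$, so that $J(Q,p)=|Q|Z(Q)$. Lemma~\ref{lem:edges} gives $Z\le C\int_\square N^2$. By Proposition~\ref{prop:overlap}, the number
\[
c_p:=\sup_h\limsup_{t\to\infty}\EE_{t+h}Z
\]
is finite, where the supremum is over all smooth $h$.

\emph{Step 1. Upper bound.} Apply \eqref{eq:subadd} to the cubes of level $j$. The error comes from edges near their faces. It tends to zero in probability, by \eqref{eq:mesh}, Lemma~\ref{lem:edges} and Proposition~\ref{prop:overlap}. Lemma~\ref{lem:lln} now gives
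\begin{equation}\label{eq:upper}
\P_t[Z>c_p+\delta]\to0\qquad\text{for every }\delta>0 .
\end{equation}
Suppose, for a contradiction, that for some $\delta>0$ there are arbitrarily large $\tau$ with
\begin{equation}\label{eq:cheap}
\P_\tau[Z\le c_p-\delta]\geq\delta .
\end{equation}

\emph{Step 2. Stopping cubes.} Fix such a $\tau$ and a smooth $h$, and work under $\P_{t+h}$. For a cube $Q$ of level $n$, let $h_Q:=(t+h+Y_n)(x_Q+2^{-n}\cdot)$. The \emph{stopping cubes} are the maximal dyadic cubes $Q\subset\square$ with $h_Q(0)\le\tau$. Since $Y_n$ drifts to $-\infty$, they cover $\square$ up to a null set. Call a stopping cube \emph{$H$-tame} if $\|h_Q-\tau\|_{C^d(B_{3d})}\le H$. We claim that, with $C$ independent of $\tau$ and $h$,
\begin{equation}\label{eq:tame}
\limsup_{t\to\infty}\EE\big[\text{volume of the stopping cubes which are not $H$-tame}\big]\le Ce^{-H/2}.
\end{equation}

Fix a point $x\in\square$ on no dyadic face, and let $Q$ be the cube of level $n$ containing it. Write $R=R_n(x_Q)$. Suppose that $Q$ is a stopping cube and that $n\geq n_0(h)$. Its parent has not stopped, so $|h_Q(0)-\tau|\le R+1$, and hence $\|h_Q-\tau\|_{C^d(B_{3d})}\le2R+2$. The probability that $Q$ is a stopping cube which is not $H$-tame is therefore at most
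\[
\EE\exp\big(2R+2-H/2-|t+h(x_Q)+Y_n(x_Q)-\tau|\big).
\]
We may assume that $|h(x_Q)-h(x)|\le1$. By stationarity and Lemma~\ref{lem:scale}, the sum over $n\geq n_0$ is at most $Ce^{-H/2}$. The probability that any cube stops before level $n_0$ tends to zero as $t\to\infty$. This proves \eqref{eq:tame}.

\emph{Step 3. The saving propagates.} Fix $H_0$ so that the bound in \eqref{eq:tame} is at most $\frac12$, and let $H\geq H_0$. Below, $o_\tau(1)$ tends to zero as $\tau\to\infty$ with $H$ fixed, uniformly in $h$. Whether a cube $Q$ of level $n$ is an $H$-tame stopping cube is determined by $\F_n$. Given $\F_n$, the mean of $Z(Q)$ is $\EE_{h_Q}Z$.

If $Q$ is $H$-tame, then $\EE_{h_Q}Z^2$ is bounded in terms of $H$, by Proposition~\ref{prop:overlap}. Together with \eqref{eq:upper} and Lemma~\ref{lem:equiv}(a), this gives $\EE_{h_Q}(Z-c_p)_+=o_\tau(1)$. If $Q$ is $H_0$-tame, then \eqref{eq:cheap} and the same lemma give $\P_{h_Q}[Z\le c_p-\delta]\geq\delta^2/C_{H_0}$. Consequently,
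\begin{equation}\label{eq:saving}
\limsup_{t\to\infty}\EE_{t+h}\sum_{Q\ H\text{-tame}}J(Q,p)\le c_p-\frac{\delta^3}{2C_{H_0}}+o_\tau(1).
\end{equation}

Now apply \eqref{eq:subadd} to the $H$-tame stopping cubes. The error is at most $C\int_{\mathcal B}N^2$, where $\mathcal B\subset\square$ is the union of the balls $O_e$ of the leftover edges. For a tame cube $Q$, let $\sigma$ be the radius of the largest empty ball contained in $Q$. Suppose that $O_e$ contains a point $x\in Q$ at distance more than $20\sigma$ from $\partial Q$. Then $O_e$ has radius at most $\sigma$, since otherwise it would contain a ball in $Q$ of radius larger than $\sigma$. For the same reason the endpoints of $e$ have $r_v\le\sigma$, so $e\in\E(Q)$. Thus $\mathcal B\cap Q$ lies within $20\sigma$ of $\partial Q$. By \eqref{eq:empty}, the ratio of $\sigma$ to the side of $Q$ has conditional mean $o_\tau(1)$. Combined with \eqref{eq:tame}, this gives $\limsup_t\EE_{t+h}|\mathcal B|\le Ce^{-H/2}+o_\tau(1)$.

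By the Cauchy--Schwarz inequality, Proposition~\ref{prop:overlap}, and \eqref{eq:saving},
\[
\limsup_{t\to\infty}\EE_{t+h}Z\le c_p-\frac{\delta^3}{2C_{H_0}}+Ce^{-H/4}+o_\tau(1).
\]
The right side does not depend on $h$. Choosing $H$ and then $\tau$ large contradicts the definition of $c_p$. So $Z\to c_p$ in probability under $\P_t$. By Lemma~\ref{lem:equiv}(a) the same holds under each $\P_{t+h}$, and by \eqref{eq:scaling} it holds for each $Z(Q)$.

\emph{Step 4. Isotropy.} Let $O$ be a rotation. Since $M$ is rotation invariant in law, $J(O\square,Op)\to c_p$. Fill all but an arbitrarily small volume of $O\square$ with finitely many dyadic cubes. Then \eqref{eq:subadd}, with the error bounded as in Step 1, gives $c_p\le c_{Op}$. Since $p$ and $O$ are arbitrary, $c_p$ does not depend on $p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:verify}]
By Lemma~\ref{lem:equiv}(b), we can cover $\Sd\setminus\Sigma$ by countably many chart balls $\Omega$ on which the law of $\mu$ is absolutely continuous with respect to that of $M$. In particular $\mu$ has full support, so (I) holds in probability.

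Suppose that events $A_m$ are determined by the points in $\Omega$ and have probability tending to zero under $\P_{\log m}$. Then their conditional probabilities given $M|_\Omega$ tend to zero in probability, so their probabilities tend to zero for $\mu$ as well. For $\overline Q\subset\Omega$, the quantity $J(Q,p)$ is determined by the points in $\Omega$. So is $N$ on $Q$, once the nearby cells are small. Hence \eqref{eq:II} and Proposition~\ref{prop:cell} hold for $\mu$. There are countably many conditions, so they all hold almost surely along a subsequence.

For the last assertion, $\EE[M^{\otimes(d+2)}]$ has a locally bounded density away from the diagonals, and $M$ has no atoms. So almost surely $M^{\otimes(d+2)}$ gives no mass to the tuples lying on a common sphere or hyperplane. Thus $M$ charges no sphere or hyperplane, and this local property passes to $\mu$.
\end{proof}

\section{Simple random walk does not converge to Brownian motion}\label{sec:srw}

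If a reversible walk is close to Brownian motion, then its effective conductances in two different places are comparable. For $d\geq3$, however, effective conductance grows like a power of the intensity, and the intensity can be changed locally by any constant factor.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Suppose that the convergence holds. By Lemma~\ref{lem:equiv}(b), there is a ball $U'$ with $\overline{U'}\subset U$ such that $\mu$ and $M$ have equivalent laws on a neighborhood of $\overline{U'}$. Take balls $A,A'$ of equal radius whose concentric dilates $3A,3A'$ have disjoint closures in $U'$. There is $c_0>0$ such that the following hold with probability tending to one.
\begin{itemize}
\item From each vertex in $A'$, the walk hits $A$ before leaving $U'$ with probability at least $c_0$.
\item From each vertex outside $2A'$, it leaves $U'$ before hitting $A'$ with probability at least $c_0$.
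\end{itemize}

Let $\capa(A,V)$ be the minimum of $\sum_e|\nabla f(e)|^2$ over functions equal to $1$ in $A$ and to $0$ outside $V$. It is the total mass of the equilibrium measure, which gives $v\in A$ its degree times the probability that the walk from $v$ leaves $V$ before returning to $A$. Let $e_A,e_{A'}$ be these measures for $V=U'$. By symmetry of the Green function of the walk killed on leaving $U'$,
\[
\sum_ve_{A'}(v)\,\mathbf P_v[\text{hit }A]=\sum_ve_A(v)\,\mathbf P_v[\text{hit }A'] .
\]
So the first property gives $c_0\capa(A',U')\le\capa(A,U')\le\capa(A,2A)$. The second, with the Markov property, gives $\capa(A',U')\geq c_0\capa(A',2A')$. Therefore, with probability tending to one,
\begin{equation}\label{eq:capcompare}
\capa(A',2A')\le c_0^{-2}\capa(A,2A).
\end{equation}

Choose $j$ with $2^{-j}<\dist(3A,3A')$, and let $M':=2^{-dj}e^{-Y_j}M$. This measure is stationary, and its restrictions to $3A$ and $3A'$ are independent. It is a rescaled copy of $M$ which is independent of $Y_j$. So Lemma~\ref{lem:equiv}(a) shows that $e^hM'$ and $M$ are equivalent in law on bounded sets, for every smooth $h$. Hence \eqref{eq:capcompare} also holds with probability tending to one for the intensity $me^hM'$, with the same $c_0$.

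Given $L>1$, take $h=0$ on $3A$ and $h=\log L$ on $3A'$. Let $T_m$ be $\capa(A,2A)$ for the Delaunay graph of a Poisson process of intensity $mM'|_{3A}$, and let $\tau_m$ be a median of $T_m$. By \eqref{eq:mesh} and equivalence, the two capacities in \eqref{eq:capcompare} agree with independent copies of $T_{Lm}$ and $T_m$, with probability tending to one. It follows that
\begin{equation}\label{eq:medians}
\tau_{Lm}\le c_0^{-2}\tau_m\qquad\text{for all }m\geq m_0(L),
\end{equation}
since otherwise \eqref{eq:capcompare} would fail with probability at least $\frac14-o(1)$ along a sequence.

On the other hand, let $f$ attain $T_m$. Apply Lemma~\ref{lem:gradient} to a fixed family of parallel segments from $\frac12A$ to the boundary of $\frac52A$. Integrating over the family and using the Cauchy--Schwarz inequality,
\[
C^{-1}\le\int g\le C\sum_{v\in\mathcal W}f^*(v)r_v^{d-1}\le C\,T_m^{1/2}\,\eps^{(d-2)/2}\Big(\int_{3A}N\Big)^{1/2}.
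\]
By \eqref{eq:mesh}, \eqref{eq:II} and equivalence, we have $\eps\le m^{-\beta}$ and $\int_{3A}N\le C$ with probability tending to one. So $\tau_m\geq C^{-1}m^{\beta(d-2)}$ for large $m$. Iterating \eqref{eq:medians} now gives $L^{\beta(d-2)}\le c_0^{-2}$. Since $d\geq3$ and $L$ is arbitrary, this is a contradiction.
\end{proof}

\end{document}
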